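# Efficient approximation schemes for clustering with outliers in minor-free and doubling metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized $(1+\varepsilon)$-approximation in time $f(\varepsilon)\,n^{O(1)}$ (an EPTAS) for $k$-median, $k$-means, non-uniform facility location and knapsack median, each with any number of outliers. The algorithm works in every proper minor-closed class of edge-weighted graphs and in metrics of bounded doubling dimension. It violates neither the budget nor the outlier bound. This answers the question of whether planar $k$-median has an EPTAS. To our knowledge it is also the first PTAS for facility location in minor-free graphs, and the first PTAS for $k$-means with outliers, even in the Euclidean plane.

## 1. Introduction

Fix an integer $p\ge1$. An instance of *budgeted clustering with outliers* consists of:

- a finite metric $(V,d)$;
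- clients $C$ and facilities $F$, each located at a point of $V$ (locations may coincide);
- an opening cost $w_f$ and a size $s_f$ for each $f\in F$;
- a budget $k$ and an outlier bound $z$.

All numbers, including distances, are nonnegative integers, and $n$ is the bit length of the input. We write $w(S)=\sum_{f\in S}w_f$, and similarly for other weights. A solution $(S,O)$ with $S\subseteq F$ and $O\subseteq C$ is *feasible* if $s(S)\le k$ and $|O|\le z$. The goal is to minimize
$$\operatorname{cost}(S,O)=w(S)+\sum_{c\in C\setminus O}d(c,S)^p .$$
Taking $w\equiv0$ and $s\equiv1$ gives $k$-median ($p=1$) and $k$-means ($p=2$). For $p=1$, taking $s\equiv0$ gives facility location and taking $w\equiv0$ gives knapsack median.

### Best previous results

**$k$-median and $k$-means in graphs.** Cohen-Addad, Klein and Mathieu [9] gave a PTAS with running time $n^{\operatorname{poly}(1/\varepsilon)}$ in minor-free graphs. EPTASes are known in fixed-dimensional Euclidean space, by Cohen-Addad [7], and in doubling metrics, by Cohen-Addad, Feldmann and Saulpic [8]. Cohen-Addad, Pilipczuk and Pilipczuk [11] asked for an EPTAS in planar graphs and remarked that the technique of [7] "seems hard to lift to the general planar case". They obtained an EPTAS for planar $k$-median that opens $(1+\varepsilon)k$ facilities, and one for uniform facility location.

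**Non-uniform facility location.** In planar graphs there is a PTAS with running time $n^{2^{O(\varepsilon^{-2}\log(1/\varepsilon))}}$ [12]. In minor-free graphs there is a quasi-polynomial scheme, based on embeddings into polylogarithmic treewidth [10]. Le [26] recently reduced that treewidth to $O(\log n/\varepsilon)$. This gives PTASes for problems with single-exponential treewidth algorithms, such as Steiner tree, but the standard dynamic programs for clustering are not single-exponential.

**Outliers.** For $p=1$ in fixed-dimensional Euclidean space, the method of Arora, Raghavan and Rao [1] gives a PTAS. For $k$-means, and for $k$-median in planar or doubling metrics, the known polynomial-time schemes are bicriteria. Friggstad, Khodamoradi, Rezapour and Salavatipour [16] open $(1+\varepsilon)k$ facilities, and show that local search has unbounded gap without this violation. In doubling metrics one can instead discard $(1+O(\varepsilon))z$ clients [8]. Without violations, constant-factor approximations are known [18, 24].

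### New results

**Theorem 1.** Fix $p$, $h$ and $D$. There is a randomized algorithm that, given an instance and $\varepsilon\in(0,1/2]$, returns with probability at least $1/2$ a feasible solution of cost at most $(1+\varepsilon)\mathrm{OPT}$. Its running time is

1. $2^{2^{O(\varepsilon^{-p}\log(1/\varepsilon))}}\,n^{O(1)}$ if $d$ is the shortest-path metric of a given connected, positively edge-weighted, $K_h$-minor-free graph;
2. $2^{(1/\varepsilon)^{O(1)}}\,n^{O(1)}$ if $d$ has doubling dimension at most $D$.

The hidden constants depend only on $p$ and on $h$ or $D$.

**Corollary 2.** For fixed $D$, $k$-means with outliers in $\mathbb R^D$, with centers allowed anywhere, has a randomized EPTAS that uses at most $k$ centers and at most $z$ outliers.

Both $k$ and $z$ are part of the input, and repetition boosts the success probability. We do not obtain near-linear time, and in case 1 the dependence on $\varepsilon$ is doubly exponential.

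### Method and credit

The starting point is the moat argument of Cohen-Addad [7]. A random decomposition may damage an object arbitrarily badly, as long as it does so with small probability. A damaged ("moat") object is handled through a known reference solution. Damaged reference facilities are added to the optimum, after room has been made by deleting facilities that are cheap to lose. The variant that relocates damaged clients is from [8].

We change this argument in two ways.

First, we replace the quadtree by a random graph of *constant* treewidth that nearly preserves each distance with probability $1-\delta$ and promises nothing otherwise (Section 6). A bound on expected distortion would not do, since even constant expected distortion requires treewidth $\Omega(\log n)$ for planar graphs [4].

Second, an approximate solution is a poor reference when there are outliers, because it may serve different clients from the optimum. We instead guess a price for budget and a price for outliers (Section 3), and build a reference forest from these prices (Section 4). The construction adapts the radii of Mettu and Plaxton [27] and the random order of Meyerson [28].

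## 2. Hosts and moats

A *host* for $(V,d)$ is a graph $H$ in which every vertex has a location in $V$, and every edge has length equal to the distance between the locations of its ends. For each $v\in V$, one vertex located at $v$ is distinguished and is also called $v$. By the triangle inequality $d_H\ge d$. We allow $d_H=\infty$.

Fix $\delta\in(0,1/2]$. A pair of vertices $x,y$ is *broken* if $d_H(x,y)>(1+\delta)d(x,y)$. A random host is *$\delta$-reliable* if each pair $u,v\in V$ is broken with probability at most $\delta$.

**Theorem 3.** One can sample a $\delta$-reliable host of size $n^{O(1)}$ and treewidth at most $\omega$, in time $(\omega n)^{O(1)}$, where

1. $\omega=(1/\delta)^{O_h(1/\delta)}$ for $K_h$-minor-free graphs;
2. $\omega=(1/\delta)^{O_D(1)}$ for doubling dimension $D$.

The proof is in Section 6. The next lemma is our form of the moat argument. It makes a prescribed shallow forest immune to damage.

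**Lemma 4.** Let $\mathcal T$ be a fixed rooted forest of depth at most two whose nodes have locations in $V$, and let $H$ be $\delta$-reliable. In polynomial time we can extend $H$ to a host $H^+$ of treewidth at most $\max\{1,\operatorname{tw}(H)\}$, which has the nodes of $\mathcal T$ as new vertices, such that:

1. no edge of $\mathcal T$ is broken in $H^+$;
2. each pair of nodes of $\mathcal T$ is broken in $H^+$ with probability at most $5\delta$.

*Proof.* Call a node a *moat node* if, for some edge on its path to the root, the pair of locations of that edge is broken in $H$. Add the nodes from the top down, each as a pendant vertex. Attach a moat node to its parent. Attach any other node to the distinguished vertex at its location, by an edge of length zero. Adding pendant vertices gives the treewidth bound.

Consider the forest edge from $x$ to its parent. If $x$ is a moat node, this edge is present in $H^+$. Otherwise neither end is a moat node, and their locations form an unbroken pair in $H$. This proves (1).

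For nodes $x,y$, consider the pair of their locations and the at most four location pairs on their root paths. If none of these five pairs is broken in $H$, then $x,y$ is not broken in $H^+$. This proves (2). ∎

## 3. Making room

Sections 3–5 apply to every metric. We assume that OPT is finite, which is easy to check.

A solution of cost zero opens only facilities with $w_f=0$ and serves only clients located at open facilities. Keep the smallest such facility at each location. A knapsack dynamic program indexed by the number of served clients then finds a zero-cost solution if one exists.

So assume $\mathrm{OPT}\ge1$, and hence $z<|C|$. Let $B$ be a power of two with $\mathrm{OPT}\le B\le2\,\mathrm{OPT}$, and put $\eta=\varepsilon^p$. For an integer $q\ge0$ and a power of two $m\ge1$, define
$$t=\frac13\Big(\frac{\eta B}{q+1}\Big)^{1/p},\qquad \lambda_f=\eta B\,\min\{1,\,s_f/m\}.$$
The algorithm tries all $B$, all $q\le z$ and all $m\le 2s(F)+1$. There are polynomially many choices. We now identify the right $q$ and $m$, starting from an optimal solution $(S^*,O^*)$.

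**Choice of $q$.** Let $y_1\le y_2\le\cdots$ be the values $d(c,S^*)^p$ for $c\in O^*$, and set $y_0=0$. Let $q\le|O^*|$ be the largest integer with $q\,y_q\le\eta B$. Obtain $O$ from $O^*$ by removing the $q$ clients closest to $S^*$. Then
$$|O|\le z-q,\qquad \operatorname{cost}(S^*,O)\le\mathrm{OPT}+\eta B\le2B,\qquad d(c,S^*)>3t\ \text{ for all }c\in O.\tag{1}$$
The last inequality holds because $(q+1)y_{q+1}>\eta B$ whenever $O\neq\emptyset$.

**Choice of $m$.** Assign each client of $C\setminus O$ to a nearest facility of $S^*$. For $f\in S^*$, let $C_f$ be the set of its clients and let $\sigma_f=\sum_{c\in C_f}d(c,f)^p$. Let $f^+$ be a nearest other facility of $S^*$ and let $e_f=d(f,f^+)$. If $|S^*|=1$, set $e_f=\infty$; in that case $C_f\neq\emptyset$.

Call $f\in S^*$ *cheap* if $|C_f|\,e_f^p\le\lambda_f$. Let $m$ be the smallest power of two for which
$$\sum_{f\text{ cheap}}\lambda_f<\eta B.\tag{2}$$
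Every $m>s(F)$ satisfies (2), so $m\le 2s(F)+1$.

**Lemma 5.** There is a nonempty $S\subseteq S^*$ with $s(S)\le k-\lfloor m/6\rfloor$ and
$$\operatorname{cost}(S,O)\le(1+\varepsilon)^{p-1}(\mathrm{OPT}+3\varepsilon B)\le2^{p+1}B.$$

*Proof.* If $m=1$, take $S=S^*$. Otherwise let $\lambda'$ be the prices for $m/2$. The facilities that are cheap under $\lambda'$ have total price at least $\eta B$, and each has price at most $\eta B$. So they contain a set $E$ with $\eta B\le\lambda'(E)\le2\eta B$. It follows that
$$s(E)\ge m/2,\qquad \sum_{f\in E}|C_f|\,e_f^p\le2\eta B.$$

In the graph on $S^*$ with edges $\{f,f^+\}$, every subgraph has at most as many edges as vertices. The graph is therefore 3-colorable, and there is an independent set $E'\subseteq E$ with $s(E')\ge m/6$. Let $S=S^*\setminus E'$, and for each $f\in E'$ send $C_f$ to $f^+\in S$. By convexity,
$$(x+y)^p\le(1+\varepsilon)^{p-1}\big(x^p+\varepsilon^{1-p}y^p\big)\qquad(x,y\ge0).\tag{3}$$
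Hence $\operatorname{cost}(S,O)\le(1+\varepsilon)^{p-1}(\mathrm{OPT}+\eta B+2\varepsilon^{1-p}\eta B)$, which gives the claim. ∎

From now on $q,m,S,O$ are as above.

## 4. The reference forest

The construction in this section uses only the instance and the numbers $B,q,m$.

**Radii.** Put $\theta=1/(2\cdot6^p)$ and $\kappa_f=w_f+\theta\lambda_f$. Let $d_j(x)$ be the distance from $x$ to its $j$-th nearest client. Define
$$r(x)=\min\Big\{t,\ \min_{g\in F,\ 1\le j\le|C|}\max\big\{d(x,g),\ d_j(x),\ (\kappa_g/j)^{1/p}\big\}\Big\}.$$
The number $r(x)^p$ is rational, so the comparisons made by the algorithm below are exact. The radii have three properties.

- **(R1)** $|r(x)-r(y)|\le d(x,y)$, because $r$ is built from 1-Lipschitz functions by minima and maxima.
- **(R2)** If $r(x)<t$, there is a facility $g(x)$ with $d(x,g(x))\le r(x)$ and $\kappa_{g(x)}\le r(x)^p\,|\{c\in C:d(c,x)\le r(x)\}|$. To see this, take a minimizing pair $(g,j)$.
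- **(R3)** For $f\in F$ we have $r(f)^p\,|\{c\in C:d(c,f)<r(f)\}|\le\kappa_f$. Indeed, if the set has $j\ge1$ elements, then $d_j(f)<r(f)$, and the pair $(f,j)$ forces $r(f)^p\le\kappa_f/j$.

**Anchors.** Scan all clients in uniformly random order. Make $c$ an *anchor* if its distance to every earlier anchor exceeds $r(c)$. Let $A$ be the set of anchors. Then
$$d(c,A)\le r(c)\ \text{ for }c\in C,\qquad d(a,a')>r(a)/2\ \text{ for distinct }a,a'\in A.\tag{4}$$
The second inequality follows from $d(a,a')>\min\{r(a),r(a')\}\ge r(a)-d(a,a')$.

**Leaders.** Scan the anchors in nondecreasing order of $r$. Make $a$ a *leader* if its distance to every earlier leader exceeds $8r(a)$. Let $L$ be the set of leaders. Then
$$d(a,L)\le8r(a)\ \text{ for }a\in A,\qquad d(\ell,\ell')>8\max\{r(\ell),r(\ell')\}\ \text{ for distinct }\ell,\ell'\in L.\tag{5}$$

**The forest.** The nodes of $\mathcal T$ are disjoint copies of $L$, $A$, $C$ and $F$. The leaders are the roots. The parent of an anchor is a nearest leader. The parent of a client or facility is a nearest anchor. We measure paths in $\mathcal T$ using $d$.

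**Lemma 6.** Let $f\in F$.

1. If $a\in A$ and $d(f,a)\le r(a)/4$, then $a$ is the parent of $f$.
2. If $\ell\in L$ and $d(f,\ell)\le2r(\ell)$, then $\mathcal T$ has a path from $f$ to $\ell$ of length at most $6r(\ell)$.

*Proof.* For (1), inequality (4) shows that every other anchor is farther than $r(a)/4$ from $f$.

For (2), note that $L\subseteq A$, so the parent $a$ of $f$ has $d(f,a)\le2r(\ell)$. Thus $d(a,\ell)\le4r(\ell)$. By (5), $\ell$ is the unique nearest leader to $a$. ∎

The next lemma says that the anchors are good centers for the unknown set $C\setminus O$.

**Lemma 7.** $\displaystyle \mathbb E\sum_{c\in C\setminus O}d(c,A)^p\le5\cdot4^pB$.

*Proof.* Fix $f\in S^*$. Write $r=r(f)$ and $N=\{c\in C_f:d(c,f)<r\}$. By (4) and (R1), every client satisfies $d(c,A)\le r+d(c,f)$. So $C_f\setminus N$ contributes at most $2^p\sigma_f$, and $d(c,A)<2r$ for $c\in N$. By (R3),
$$|N|\,r^p\le w_f+\theta\lambda_f.\tag{6}$$
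It remains to bound the contribution of $N$, which we may assume is nonempty.

*Case 1: $f$ is cheap.* By (6), $N$ contributes at most $2^p(w_f+\lambda_f)$.

*Case 2: $f$ is not cheap and $e_f<6r$.* Then $\theta\lambda_f\le\theta|C_f|(6r)^p=|C_f|r^p/2$. Also $|C_f\setminus N|\,r^p\le\sigma_f$. Adding this to (6) gives
$$|C_f|r^p\le w_f+\sigma_f+|C_f|r^p/2.$$
So $N$ contributes at most $2^p|C_f|r^p\le2^{p+1}(w_f+\sigma_f)$.

*Case 3: $f$ is not cheap and $e_f\ge6r$.* Let $N'=\{c\in C:d(c,f)<3r\}$. Since $r\le t$, (1) shows that $N'$ is disjoint from $O$. Since $e_f\ge6r$, the unique nearest facility of $S^*$ to each client of $N'$ is $f$. Hence $N\subseteq N'\subseteq C_f$.

Let $c_0$ be the first client of $N'$ in the random order. It is uniform on $N'$, so $\mathbb E\,d(c_0,f)^p\le\sigma_f/|N'|$.

If $c_0\in N$, then every earlier anchor lies outside $N'$ and is at distance more than $2r>r(c_0)$ from $c_0$. So $c_0$ is an anchor. If $c_0\notin N$, then $2r\le2d(c_0,f)$. In both cases,
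$$d(c,A)\le d(c,f)+2d(c_0,f)\qquad\text{for all }c\in N.$$
The expected contribution of $N$ is therefore at most $2^{p-1}(1+2^p)\sigma_f\le4^p\sigma_f$.

Summing over $f$ and using (1) and (2), the total is at most
$$2\cdot4^p\operatorname{cost}(S^*,O)+2^p\sum_{f\text{ cheap}}\lambda_f\le5\cdot4^pB.\qquad∎$$

## 5. A near-optimal solution survives in the host

Set $\delta=\eta/(40\cdot4000^p)$. Sample a $\delta$-reliable host $H$ independently of $\mathcal T$, and let $H^+$ be given by Lemma 4. The clients and facilities are vertices of $H^+$, so we can evaluate solutions using $d_{H^+}$.

**Proposition 8.** With probability at least $1/2$, some feasible solution has cost at most $(1+\delta)^p\operatorname{cost}(S,O)+\eta B$ in $H^+$.

*Proof.* For each node $x$ of $\mathcal T$, fix a facility $f_x\in S$ nearest to $x$ under $d$. Say that $x$ *fails* if the pair $x,f_x$ is broken in $H^+$. Conditioned on $\mathcal T$, each node fails with probability at most $5\delta$. For $c\in C\setminus O$ put
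$$b_c=d(c,S)+d(c,A).$$

**Exposed leaders.** Call a leader $\ell$ *exposed* if $2r(\ell)<d(\ell,S)<t$. Then $r(\ell)<t$, so (R2) supplies a facility $g(\ell)$.

Every client $c$ within distance $r(\ell)$ of an exposed leader $\ell$ satisfies $r(\ell)<d(c,S)<2t$. Since $S\subseteq S^*$, (1) shows that $c\notin O$. By (5), these sets of clients are disjoint for different leaders. So (R2) gives
$$\sum_{\ell\text{ exposed}}\kappa_{g(\ell)}\le\sum_{c\in C\setminus O}d(c,S)^p\le2^{p+1}B.\tag{7}$$

**The damage is small.** Define
$$Z=\sum_{\substack{c\in C\setminus O\\ c\text{ fails}}}b_c^p\ +\sum_{\substack{\ell\text{ exposed}\\ \ell\text{ fails}}}\kappa_{g(\ell)}.$$
Lemmas 5 and 7 give $\mathbb E\sum_c b_c^p\le2^{p-1}(2^{p+1}+5\cdot4^p)B\le3\cdot8^pB$. Together with (7), this yields
$$\mathbb E Z\le5\delta\cdot4\cdot8^pB=\frac{\eta B}{2\cdot500^p}.$$
By Markov's inequality, $Z\le\eta B/500^p$ with probability at least $1/2$. Assume that this holds.

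**The repaired solution.** Let
$$T=\{g(\ell):\ell\text{ is exposed and fails}\},\qquad O_1=\{c\in C\setminus O: c\text{ fails and }b_c\ge t/36\}.$$
We show that $(S\cup T,\ O\cup O_1)$ has the required properties.

*Budget.* We have $\lambda(T)\le Z/\theta\le2(6/500)^p\eta B<\eta B/6$. In particular each $g\in T$ has $\lambda_g<\eta B$, so $\lambda_g=\eta Bs_g/m$. Hence $s(T)\le m/6$. Sizes are integers, so $s(T)\le\lfloor m/6\rfloor$, and Lemma 5 gives $s(S\cup T)\le k$.

*Outliers.* Each client of $O_1$ contributes at least $(t/36)^p=\eta B/(108^p(q+1))$ to $Z$. So $|O_1|<q+1$, and (1) gives $|O\cup O_1|\le z$.

*Connections.* We claim that every $c\in C\setminus O$ with $b_c<t/36$ satisfies
$$d_{H^+}(c,S\cup T)\le500\,b_c.\tag{8}$$
By Lemma 4, every path in $\mathcal T$ can be followed in $H^+$ at a loss of a factor at most $1+\delta\le2$. Let $a$ be the parent of $c$, so that $d(a,S)\le b_c$.

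If $d(a,S)\le r(a)/4$, then $a$ is the parent of $f_a$ by Lemma 6(1). The forest path $c,a,f_a$ has length at most $2b_c$, and (8) follows.

Otherwise $r(a)<4b_c$. Let $\ell$ be the parent of $a$. By (5) and (R1),
$$d(a,\ell)\le32b_c,\qquad r(\ell)\le36b_c,\qquad d(\ell,S)\le33b_c<t.$$
The forest path from $c$ to $\ell$ has length at most $33b_c$. There are three cases.

- If $\ell$ is not exposed, then $d(\ell,f_\ell)\le2r(\ell)$. Lemma 6(2) gives a forest path from $\ell$ to $f_\ell$ of length at most $216b_c$.
- If $\ell$ is exposed and fails, then $g(\ell)\in T$. Lemma 6(2) gives a forest path from $\ell$ to $g(\ell)$ of length at most $216b_c$.
- If $\ell$ is exposed and does not fail, then $d_{H^+}(\ell,f_\ell)\le2\cdot33b_c$.

In each case $d_{H^+}(c,S\cup T)\le2(33+216)b_c$, which proves (8).

*Cost.* A served client that does not fail pays at most $(1+\delta)^pd(c,S)^p$. A served client that fails pays at most $500^pb_c^p$ by (8). Finally, $w_g\le\kappa_g$ for $g\in T$. The total cost is therefore at most $(1+\delta)^p\operatorname{cost}(S,O)+500^pZ$, and $500^pZ\le\eta B$. ∎

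## 6. Reliable hosts: proof of Theorem 3

We use three known results.

**Fact A** (random partitions; [15, 22] for minor-free graphs, [17, 29] for doubling metrics). There is $\beta\ge1$, depending only on $h$ or $D$, with the following property. For every $\Delta>0$ one can sample in polynomial time a partition of $V$ into sets of $d$-diameter at most $\Delta$ that separates each pair $u,v$ with probability at most $\beta\,d(u,v)/\Delta$.

**Fact B** (Demaine, Hajiaghayi and Kawarabayashi [13]). Given a $K_h$-minor-free graph and an integer $M\ge2$, one can partition its vertices in polynomial time into $M$ classes such that deleting any one class leaves treewidth $O_h(M)$.

For the third fact, let the vertices of an edge-weighted graph $G$ be partitioned into parts that are totally ordered by $\preceq$. A part $Y$ is *weakly $R$-reachable* from a part $X$ if some path of length at most $R$ goes from a vertex of $X$ to a vertex of $Y$ and meets only parts $\succeq Y$.

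**Fact C** (Bourneuf and Pilipczuk [3], building on [5]). Given a $K_h$-minor-free edge-weighted graph and $\rho>0$, one can compute in polynomial time an ordered partition into connected parts of strong diameter at most $\rho$ with the following property. For every $\Gamma>1$, at most $W(\Gamma)=O_h(\Gamma^h)$ parts are weakly $\Gamma\rho$-reachable from any one part.

### 6.1 One scale in a minor-free graph

The proof below combines reachability sets with random deletion, as Dvořák and Lahiri [14] do for unweighted graphs. Its first step is a form of the shortcut property of [5].

**Lemma 9.** Let $G$ be $K_h$-minor-free, $\rho>0$, $\Gamma\ge2$ and $\delta'\in(0,1)$. One can sample a host with at most $2|V|$ vertices and treewidth $O_h(\Gamma^{h+1}/\delta')$ such that, for all $u,v$ with $d(u,v)\le\Gamma\rho$,
$$\Pr\big[d_H(u,v)\le d(u,v)+2\rho\big]\ge1-\delta'.$$

*Proof.* Apply Fact C and contract each part to a vertex. The resulting graph $Q$ is $K_h$-minor-free. Put $b=2^{W(2)}=O_h(1)$.

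**Short walks.** We claim that for every path $P$ in $G$ of length at most $\Gamma\rho$, the parts containing its ends are joined in $Q$ by a walk of at most $b\Gamma$ parts, all of which meet $P$.

First suppose that $P$ has length at most $2\rho$. Let $Y$ be the smallest part meeting $P$. Let $P'$ be the portion of $P$ strictly before its first vertex in $Y$, and let $P''$ be the portion strictly after its last vertex in $Y$. Define the walk recursively as the walk for $P'$, then $Y$, then the walk for $P''$. Empty portions contribute nothing.

A branch of this recursion consists of nested nonempty subpaths $P_1\supset\dots\supset P_j$ whose smallest parts $Y_1,\dots,Y_j$ are distinct. Take a vertex $x\in P_j$. A subpath of $P_i$ shows that $Y_i$ is weakly $2\rho$-reachable from the part containing $x$. So $j\le W(2)$, and the walk has fewer than $b$ parts.

In general, cut $P$ greedily into vertex-disjoint maximal subpaths of length at most $2\rho$. Each subpath except the last, together with the next edge, has length more than $2\rho$. So there are at most $\Gamma/2+1\le\Gamma$ subpaths. Concatenating their walks proves the claim.

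**The host.** Apply Fact B to $Q$ with $M=\lceil2b\Gamma/\delta'\rceil$, and delete a uniformly random class. Call the remaining graph $Q'$.

For each part $Y$ of $Q'$, consider the subgraph of $Q'$ induced by the parts from which $Y$ is weakly $\Gamma\rho$-reachable in $G$. Let $Q_Y$ be its connected component containing $Y$. Each part belongs to at most $W(\Gamma)$ of the graphs $Q_Y$.

The host consists of $V$ and, for each $Y\in V(Q')$, a new vertex $o_Y$ located at any point of $Y$. Join $o_Y$ to every $v\in V$ whose part lies in $Q_Y$. There are no other edges.

**Treewidth.** Take a tree decomposition of $Q'$ of width $O_h(M)$. Replace each bag by the set of all $o_Y$ for which $Q_Y$ meets that bag. The new bags have size $O_h(M\,W(\Gamma))$. Since $Q_Y$ is connected, the bags containing $o_Y$ form a subtree.

If $v$ lies in a surviving part $X$, then all neighbors of $v$ lie in any bag that originally contained $X$. Attach to that bag a leaf bag consisting of $v$ and its neighbors. Vertices in deleted parts are isolated. So the treewidth is $O_h(\Gamma^{h+1}/\delta')$.

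**Distances.** Let $P$ be a shortest $u$–$v$ path, of length at most $\Gamma\rho$. Let $Y$ be the smallest part meeting $P$, and let $y\in P\cap Y$. Then $Y$ is weakly $\Gamma\rho$-reachable from every part meeting $P$.

The short walks for $P[u,y]$ and $P[y,v]$ use at most $2b\Gamma$ parts in total. With probability at least $1-\delta'$, none of these parts is deleted. In that case both walks lie in $Q_Y$, so $u$ and $v$ are both adjacent to $o_Y$. Since $d(o_Y,y)\le\rho$, we get $d_H(u,v)\le d(u,v)+2\rho$. ∎

*Remark.* Let $G$ have diameter $\Phi$. Apply Lemma 9 with $\rho=\varepsilon\Phi/4$, $\Gamma=4/\varepsilon$ and $\delta'=\varepsilon/4$, and join one vertex to all the others. This gives expected additive distortion $\varepsilon\Phi$ with treewidth $O_h(\varepsilon^{-h-2})$. It removes the dependence on the number of vertices from the bound $O_h(\varepsilon^{-2}(\log\log|V|)^2)$ of Filtser and Le [19].

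### 6.2 All scales

Assume $|V|\ge2$. Take scales $\Delta_0<1$ and $\Delta_{i+1}\ge2\Delta_i$, and let $I$ be the first index with $\Delta_I\ge\operatorname{diam}(V)$. For $i<I$, sample a partition $\mathcal P_i$ by Fact A with diameter bound $\Delta_i$. Let $\mathcal P_I=\{V\}$.

The *level-$i$ clusters* are the sets of the common refinement of $\mathcal P_i,\dots,\mathcal P_I$. They have diameter at most $\Delta_i$. The clusters of all levels form a tree, whose leaves are the singletons at level 0. A union bound gives
$$\Pr[u,v\text{ lie in different level-}i\text{ clusters}]\le2\beta\,d(u,v)/\Delta_i.\tag{9}$$
The number of clusters is polynomial in $n$.

**Minor-free graphs.** We use widely spaced scales with a random offset; related devices appear in [6, 12]. Let
$$\Lambda=\lceil8\beta/\delta\rceil,\qquad J=\lceil8/\delta\rceil,\qquad \Delta_i=\Lambda^{(i-1)J+j_0},$$
where $j_0$ is uniform in $\{0,\dots,J-1\}$.

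For every cluster $X$, choose a point $x_X\in X$ and create a vertex $o_X$ located there. The vertices $o_X$ of the level-0 clusters are the distinguished vertices of the host. For each cluster $X$ at level $i\ge1$, do the following.

1. Add a new, independently sampled host $H_X$ for all of $V$, given by Lemma 9 with $\rho=\Delta_{i-1}$, $\Gamma=\Lambda^J$ and $\delta'=\delta/2$.
2. Join $o_X$ to every vertex of $H_X$.
3. For every child $Y$ of $X$, join $o_Y$ to the distinguished copy of $x_Y$ in $H_X$. This edge has length zero.

The pieces $H_X+o_X$ and the level-0 vertices are joined by single edges in the pattern of a tree. So the treewidth is $O_h(\Lambda^{J(h+1)}/\delta)=(1/\delta)^{O_h(1/\delta)}$. If $u$ lies in a level-$j$ cluster $Y$, then climbing the tree gives
$$d_H(u,o_Y)\le\Delta_1+\dots+\Delta_j\le2\Delta_j.\tag{10}$$

Fix $u\ne v$, and let $e\ge0$ be the integer with $\Lambda^e\le d(u,v)<\Lambda^{e+1}$. Except with probability $2/J\le\delta/4$, neither $e$ nor $e+1$ is congruent to $j_0$ modulo $J$. Then some $i\in\{1,\dots,I\}$ satisfies
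$$\Lambda\Delta_{i-1}\le d(u,v)\le\Delta_i/\Lambda.$$

Condition on such a $j_0$. By (9), except with probability $2\beta/\Lambda\le\delta/4$, the points $u$ and $v$ lie in one level-$i$ cluster $X$. Let $Y\ni u$ and $Y'\ni v$ be children of $X$. Then $d(x_Y,x_{Y'})\le\Delta_i=\Gamma\rho$, where $\rho=\Delta_{i-1}$.

Now condition on the clusters as well. Except with probability $\delta/2$, the distance from $x_Y$ to $x_{Y'}$ in $H_X$ is at most $d(x_Y,x_{Y'})+2\rho\le d(u,v)+4\rho$. With (10), this gives
$$d_H(u,v)\le d(u,v)+8\rho\le(1+8/\Lambda)\,d(u,v)\le(1+\delta)\,d(u,v).$$
The three failure probabilities sum to at most $\delta$.

**Doubling metrics.** We use Talwar's portal construction [29] with a constant number of portals. Let $\Delta_i=2^{i-1}$ and $\gamma=\delta^2/(32\beta)$. For each level-$i$ cluster $X$, create a set $N_X$ of new vertices located at a maximal $\gamma\Delta_i$-separated subset of $X$. By the doubling property, $|N_X|\le(2/\gamma)^{O(D)}$. The level-0 vertices are the distinguished ones.

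Make $N_X\cup N_{X'}$ a clique whenever $X'$ is the parent of $X$. These cliques, together with the portal set of the root, are the bags of a tree decomposition of width $(1/\delta)^{O_D(1)}$.

Fix $u\ne v$. Let $i\le I$ be the first index with $\Delta_i\ge2\beta d(u,v)/\delta$, or let $i=I$ if there is none. Then $\Delta_i\le4\beta d(u,v)/\delta$. The points $u$ and $v$ share a level-$i$ cluster with probability at least $1-\delta$, by (9) or because $i=I$.

In that event, climb from each of $u$ and $v$ to level $i$, using the portal nearest to that point at every level. Each climb has length at most $\sum_{j=1}^i\gamma(\Delta_{j-1}+\Delta_j)\le3\gamma\Delta_i$. The two final portals are at host distance at most $d(u,v)+2\gamma\Delta_i$. Hence
$$d_H(u,v)\le d(u,v)+8\gamma\Delta_i\le(1+\delta)\,d(u,v).$$
This proves Theorem 3. ∎

## 7. Bounded treewidth

We round distances on a shallow tree decomposition, following the method of Lampis [25] and of Katsikarelis, Lampis and Paschos [21].

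**Lemma 10.** Consider an instance of bit length $n$ on a graph $H$ of treewidth at most $\omega$, where $\omega\ge1$. Let $U\ge1$ be a given upper bound on its optimum $U^*$. In time $2^{O(\omega^2)}\varepsilon^{-O(\omega)}n^{O(1)}$ one can find a feasible solution of cost at most $U^*+O_p(\varepsilon)\,U$.

*Proof.* A tree decomposition of width $O(\omega)$ can be found in time $2^{O(\omega)}n^{O(1)}$ [23]. It can be made rooted and binary with height $O(\log n)$, keeping the width $O(\omega)$ [2]. By attaching balanced binary trees of copies of bags, give each client and each facility its own leaf, whose bag contains only its vertex. The height $\tau$ is still $O(\log n)$. Write $V_\alpha$ for the bag of node $\alpha$.

**The grid.** Let $\gamma=\varepsilon/(4\tau+2)$, so that $(1+\gamma)^{2\tau+1}\le1+\varepsilon$. Let $\mu$ be the largest integer power of two not exceeding $\varepsilon(U/|C|)^{1/p}$. The grid consists of $\infty$ and the numbers $\mu(1+\gamma)^j$ for $j\ge0$, up to the first one that is at least $4U^{1/p}$. It has $(\varepsilon^{-1}\log n)^{O(1)}$ elements. Let $\langle x\rangle$ be the smallest grid value that is at least $x$.

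**Labels.** A set $S$ of open facilities determines labels $\mathrm{in}_\alpha(x)$ and $\mathrm{all}_\alpha(x)$ for $x\in V_\alpha$, as follows. At the leaf of an open facility, $\mathrm{in}=\mu$. At every other leaf, $\mathrm{in}=\infty$. At an internal node,
$$\mathrm{in}_\alpha(x)=\Big\langle\min_{\alpha'\text{ child of }\alpha,\ x'\in V_{\alpha'}}\big(\mathrm{in}_{\alpha'}(x')+d_H(x',x)\big)\Big\rangle.$$
At the root, $\mathrm{all}=\mathrm{in}$. At a node $\alpha$ with parent $\pi$,
$$\mathrm{all}_\alpha(x)=\min\Big\{\mathrm{in}_\alpha(x),\ \Big\langle\min_{x'\in V_\pi}\big(\mathrm{all}_\pi(x')+d_H(x',x)\big)\Big\rangle\Big\}.$$
Let $\tilde d(c)$ be the $\mathrm{all}$ label at the leaf of client $c$. By induction, every label at $x$ is at least $d_H(x,S)$. We claim that
$$d_H(c,S)\le U^{1/p}\quad\Longrightarrow\quad\tilde d(c)\le(1+\varepsilon)\big(d_H(c,S)+\mu\big).\tag{11}$$

Take a shortest path $P$ to $c$ from a nearest open facility $f$. Let $\alpha_0,\dots,\alpha_j$, with $j\le2\tau$, be the tree path from the leaf of $f$ to the leaf of $c$. The bags meeting a connected subgraph form a subtree. So if $x_i\in V_{\alpha_i}\cap P$, then the portion of $P$ from $x_i$ to $c$ meets $V_{\alpha_{i+1}}$. We can therefore choose vertices $x_i\in V_{\alpha_i}$ that occur in order along $P$, with $x_0=f$ and $x_j=c$.

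Follow the $\mathrm{in}$ labels of these vertices up the tree path and their $\mathrm{all}$ labels down. By induction, the label of $x_i$ is at most $(1+\gamma)^i(\mu+d_H(f,x_i))$. This bound never exceeds $4U^{1/p}$, so no value is rounded to $\infty$. This proves (11).

**Surrogate cost.** Charge $w_f$ for each open facility and $\tilde d(c)^p$ for each served client. Round each charge up to a multiple of $\varepsilon U/(|C|+|F|)$. The resulting *surrogate cost* is never below the true cost. By (11) and (3), an optimal solution has surrogate cost at most
$$(1+\varepsilon)^{2p-1}(U^*+\varepsilon U)+\varepsilon U=U^*+O_p(\varepsilon)U.$$
This is at most $5^pU$, so only $O_p(n/\varepsilon)$ cost values need to be kept.

**The table.** An entry is indexed by a node $\alpha$, its two label vectors, and the number of outliers and the surrogate cost in its subtree. It stores the minimum total size of the open facilities in the subtree. The minimum is over all choices and labelings of the subtree that match the index and satisfy every label equation there, except the equation defining $\mathrm{all}_\alpha$.

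Leaf entries are immediate. Every other equation involves only a node and its children. So each entry is computed by enumerating entries of the children and checking these equations. At the root, impose $\mathrm{all}=\mathrm{in}$, and take the cheapest entry with at most $z$ outliers and size at most $k$. Sizes and outlier counts are never rounded, so the solution is feasible.

The running time is $(\varepsilon^{-1}\log n)^{O(\omega)}n^{O(1)}$. Since $(\log n)^x\le2^{x^2+(\log\log n)^2}=2^{x^2}\cdot O(n)$, this is within the stated bound. ∎

## 8. Proofs of the main results

**Proof of Theorem 1.** Handle the case $\mathrm{OPT}=0$ as in Section 3. Otherwise, do the following for each guess $(B,q,m)$.

1. Build the random forest $\mathcal T$ of Section 4.
2. Independently sample a $\delta$-reliable host by Theorem 3, with $\delta=\varepsilon^p/(40\cdot4000^p)$.
3. Form $H^+$ by Lemma 4.
4. Run the algorithm of Lemma 10 on $H^+$ with $U=8^pB$.

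Return the cheapest feasible solution found, with costs evaluated in the original metric.

Consider the right guess. By Proposition 8 and Lemma 5, with probability at least $1/2$ the optimum in $H^+$ is at most
$$(1+\delta)^p(1+\varepsilon)^{p-1}(\mathrm{OPT}+3\varepsilon B)+\eta B.$$
This quantity is at most $8^pB$, and it is $(1+O_p(\varepsilon))\mathrm{OPT}$. Lemma 10 loses a further $O_p(\varepsilon)\mathrm{OPT}$. Since $d\le d_{H^+}$, the solution costs no more in the original metric. Dividing $\varepsilon$ by a constant depending on $p$ gives the approximation guarantee.

There are polynomially many guesses. The treewidth is $2^{O(\varepsilon^{-p}\log(1/\varepsilon))}$ in the minor-free case and $(1/\varepsilon)^{O(1)}$ in the doubling case. Lemma 10 then gives the stated running times. ∎

**Proof of Corollary 2.** Scale the clients to have integer coordinates, and let $\Phi$ be their diameter. Projecting a center onto their convex hull increases no distance to a client. So we may assume that all centers lie in the hull.

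We use a standard exponential grid of candidates (compare [20]). Include every client location. For each client $c$ and each integer power of two $R\in[\varepsilon/2,\,2\Phi]$, also include $O_D(\varepsilon^{-D})$ rational grid points that come within $\varepsilon R$ of every point of the ball of radius $R$ around $c$.

Consider a center at distance $\rho$ from its nearest client $c$.

- If $\rho\le\varepsilon/2$, move it to $c$. Clients at other locations were at distance at least $1/2$ from it, so no client's distance grows by more than a factor $1+\varepsilon$.
- Otherwise choose $R\in[\rho,2\rho)$ and move the center by at most $2\varepsilon\rho$ to a candidate. No client's distance grows by more than a factor $1+2\varepsilon$.

Finally, round all distances up to multiples of a rational unit that is at most $\varepsilon$ times the smallest positive distance, and rescale to integers. The result is a metric of doubling dimension $O(D)$ that distorts distances by a factor at most $1+\varepsilon$. Apply Theorem 1 with $p=2$, $w\equiv0$ and $s\equiv1$, and rescale $\varepsilon$. ∎

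## References

1. S. Arora, P. Raghavan, S. Rao. Approximation schemes for Euclidean $k$-medians and related problems. STOC 1998.
2. H. Bodlaender, T. Hagerup. Parallel algorithms with optimal speedup for bounded treewidth. SIAM J. Comput., 1998.
3. R. Bourneuf, Ma. Pilipczuk. Bounding $\varepsilon$-scatter dimension via metric sparsity. SODA 2025; arXiv:2410.10191.
4. D. Carroll, A. Goel. Lower bounds for embedding into distributions over excluded minor graph families. ESA 2004.
5. H.-C. Chang, J. Conroy, H. Le, L. Milenković, S. Solomon, C. Than. Shortcut partitions in minor-free graphs: Steiner point removal, distance oracles, tree covers, and more. SODA 2024; arXiv:2308.00555.
6. H.-C. Chang, J. Conroy, H. Le, L. Milenković, S. Solomon, C. Than. Covering planar metrics (and beyond): $O(1)$ trees suffice. FOCS 2023.
7. V. Cohen-Addad. A fast approximation scheme for low-dimensional $k$-means. SODA 2018.
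8. V. Cohen-Addad, A. E. Feldmann, D. Saulpic. Near-linear time approximation schemes for clustering in doubling metrics. J. ACM, 2021; arXiv:1812.08664.
9. V. Cohen-Addad, P. Klein, C. Mathieu. Local search yields approximation schemes for $k$-means and $k$-median in Euclidean and minor-free metrics. FOCS 2016; arXiv:1603.09535.
10. V. Cohen-Addad, H. Le, Ma. Pilipczuk, Mi. Pilipczuk. Planar and minor-free metrics embed into metrics of polylogarithmic treewidth with expected multiplicative distortion arbitrarily close to 1. FOCS 2023; arXiv:2304.07268.
11. V. Cohen-Addad, Ma. Pilipczuk, Mi. Pilipczuk. Efficient approximation schemes for uniform-cost clustering problems in planar graphs. ESA 2019; arXiv:1905.00656.
12. V. Cohen-Addad, Ma. Pilipczuk, Mi. Pilipczuk. A polynomial-time approximation scheme for facility location on planar graphs. FOCS 2019; arXiv:1904.10680.
13. E. Demaine, M. Hajiaghayi, K. Kawarabayashi. Algorithmic graph minor theory: decomposition, approximation, and coloring. FOCS 2005.
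14. Z. Dvořák, A. Lahiri. Approximation schemes for bounded distance problems on fractionally treewidth-fragile graphs. ESA 2021.
15. J. Fakcharoenphol, K. Talwar. An improved decomposition theorem for graphs excluding a fixed minor. RANDOM-APPROX 2003.
16. Z. Friggstad, K. Khodamoradi, M. Rezapour, M. R. Salavatipour. Approximation schemes for clustering with outliers. SODA 2018; arXiv:1707.04295.
17. A. Gupta, R. Krauthgamer, J. R. Lee. Bounded geometries, fractals, and low-distortion embeddings. FOCS 2003.
18. A. Gupta, B. Moseley, R. Zhou. Structural iterative rounding for generalized $k$-median problems. ICALP 2021; arXiv:2009.00808.
19. A. Filtser, H. Le. Low treewidth embeddings of planar and minor-free metrics. FOCS 2022; arXiv:2203.15627.
20. S. Har-Peled, S. Mazumdar. On coresets for $k$-means and $k$-median clustering. STOC 2004.
21. I. Katsikarelis, M. Lampis, V. Paschos. Structural parameters, tight bounds, and approximation for $(k,r)$-center. Discrete Appl. Math., 2019.
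22. P. Klein, S. Plotkin, S. Rao. Excluded minors, network decomposition, and multicommodity flow. STOC 1993.
23. T. Korhonen. A single-exponential time 2-approximation algorithm for treewidth. FOCS 2021.
24. R. Krishnaswamy, S. Li, S. Sandeep. Constant approximation for $k$-median and $k$-means with outliers via iterative rounding. STOC 2018; arXiv:1711.01323.
25. M. Lampis. Parameterized approximation schemes using graph widths. ICALP 2014.
26. H. Le. Planar graphs embed into graphs with treewidth $O(\log n/\varepsilon)$. arXiv:2611.31072, 2026.
27. R. Mettu, C. G. Plaxton. The online median problem. SIAM J. Comput., 2003.
28. A. Meyerson. Online facility location. FOCS 2001.
29. K. Talwar. Bypassing the embedding: algorithms for low dimensional metrics. STOC 2004.
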